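\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\IP}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\RRe}{Re}

\begin{document}
\title{An $h$-principle for nondegenerate $\Z_2$-harmonic $1$-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

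\begin{abstract}
We determine which branching sets and cohomology classes are realized by nondegenerate $\Z_2$-harmonic $1$-forms on a closed oriented manifold of dimension $n\geq 3$. The class must be nonzero and a certain line bundle on the branching set must be trivial, and there is no other obstruction. The required metric is obtained from an arbitrary one by a change in an arbitrarily small neighborhood of the branching set. The change can be taken conformal if the branching set is allowed to move slightly. The construction works in families and determines the weak homotopy type of the space of all such metrics. In particular, a link in $S^3$ is the branching set of a nondegenerate $\Z_2$-harmonic $1$-form if and only if its determinant vanishes.
\end{abstract}
\maketitle

\section{Introduction}\label{S_1}

A $\Z_2$-harmonic $1$-form is a harmonic $1$-form that is defined up to sign away from a set of codimension two. These forms entered geometry through Taubes' compactness theorem for flat $PSL(2,\CC)$ connections \cite{Taubes}. They also describe branched deformations of special Lagrangians \cite{He23}, and they are the proposed input for resolving certain $G_2$-orbifolds \cite[Section 5]{Yan}. The geometric applications call for nondegenerate forms, whose deformation theory is due to Donaldson \cite{Donaldson}.

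Throughout, $M$ is a closed connected oriented $n$-manifold and $\Sigma\subset M$ is a nonempty closed oriented submanifold of codimension $2$. We fix a flat Euclidean real line bundle $L$ over $M\setminus\Sigma$ with monodromy $-1$ around every meridian of $\Sigma$.

\begin{definition}\label{S_1_Defn}
A \textbf{multivalued harmonic $1$-form} on $(M,g)$ with branching set $\Sigma$ is an $L$-valued $1$-form $\alpha$ with $|\alpha|\in L^2$ and $\ud\alpha=\ud^*\alpha=0$. It is \textbf{$\Z_2$-harmonic} if $|\nabla\alpha|\in L^2$. It is \textbf{nondegenerate} if, moreover, $|\alpha|\geq c\,\mathrm{dist}(\cdot,\Sigma)^{1/2}$ near $\Sigma$ for some $c>0$.
\end{definition}

For every metric, each class $h\in H^1(M\setminus\Sigma;L)$ has a unique multivalued harmonic representative $\alpha$. Let $N$ be the normal bundle of $\Sigma$, regarded as a complex line bundle, and let $\zeta$ be the $N$-valued normal coordinate. The bundle $L$ determines a square root $N^{1/2}$. Near $\Sigma$ one has
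\[
\alpha=\ud\big(\RRe(A\zeta^{1/2})+O(|\zeta|)\big),\qquad A\in\Gamma(\Sigma,N^{-1/2}).
\]
The form is $\Z_2$-harmonic exactly when $A\equiv0$. In that case
\begin{equation}\label{S_1_Eqn_B}
\alpha=\ud\big(\RRe(B\zeta^{3/2})+O(|\zeta|^2)\big),\qquad B\in\Gamma(\Sigma,N^{-3/2}),
\end{equation}
and it is nondegenerate exactly when $B$ has no zero.

The equation $A\equiv0$ imposes infinitely many conditions on the metric. The basic existence problem asks for which $(\Sigma,L,h)$ they can be met with $B$ nowhere zero. It is clearly necessary that $h\neq0$ and that $N^{-3/2}$ be trivial. Our first result says that nothing else is needed.

\begin{theorem}\label{S_1_Thm_existence}
Let $n\geq3$. A class $h\in H^1(M\setminus\Sigma;L)$ is represented, for some Riemannian metric, by a nondegenerate $\Z_2$-harmonic $1$-form with branching set $\Sigma$ if and only if $h\neq0$ and $N^{-3/2}$ is trivial. In this case, given any metric $g$ and any neighborhood $U$ of $\Sigma$, the metric can be chosen equal to $g$ outside $U$.
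\end{theorem}

The main result of this paper describes the space of all solutions. Let $\cN_h$ be the set of metrics for which the representative of $h$ is nondegenerate, with the $C^\infty$ topology. Let $\Gamma^\times(N^{-3/2})$ be the space of nowhere vanishing smooth sections. Here we fix a Euclidean structure on $N=TM|_\Sigma/T\Sigma$, and identify it with the one induced by any given metric through the positive self-adjoint isometry. Thus $B$ lies in a bundle that is independent of the metric.

\begin{theorem}\label{S_1_Thm_h}
Let $n\geq3$ and $h\neq0$. Then the leading coefficient
\[
B:\cN_h\longrightarrow\Gamma^\times(N^{-3/2})
\]
is a surjective Serre fibration and a weak homotopy equivalence. In particular, if $N^{-3/2}$ is trivial, then the path components of $\cN_h$ are in bijection with $H^1(\Sigma;\Z)$, and each is weakly equivalent to a torus of dimension $b_0(\Sigma)$.
\end{theorem}

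Thus, for fixed $(\Sigma,L,h)$, the homotopy class of $B$ is the only deformation invariant of a nondegenerate form.

The metric cannot be prescribed completely, because the Bochner formula rules out nonzero $\Z_2$-harmonic $1$-forms when the Ricci curvature is positive. Its conformal class can be prescribed. When $\Sigma'$ is close to $\Sigma$, we transport $L$ and $h$ by a small isotopy.

\begin{theorem}\label{S_1_Thm_conformal}
Let $n\geq3$ and $h\neq0$, and suppose that $N^{-3/2}$ is trivial. Let $g$ be any metric and $U$ any neighborhood of $\Sigma$. Then there are $f\in C_c^\infty(U)$ and a submanifold $\Sigma'$, as close to $\Sigma$ in $C^\infty$ as we please, such that $h$ is represented on $(M,e^fg)$ by a nondegenerate $\Z_2$-harmonic $1$-form with branching set $\Sigma'$.
\end{theorem}

All three theorems fail for $n=2$. There the forms come from holomorphic quadratic differentials, so the genus bounds the number of branch points. In higher dimensions we obtain the following consequences.

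\begin{corollary}\label{S_1_Cor}
Let $n\geq3$.
\begin{enumerate}
\item A link in $S^3$ is the branching set of a nondegenerate $\Z_2$-harmonic $1$-form for some metric if and only if its determinant is zero.
\item Every conformal class on every closed connected oriented $n$-manifold contains a metric that carries a nondegenerate $\Z_2$-harmonic $1$-form with nonempty branching set.
\item Suppose that $h\neq0$ and that $N$ and $N^{-3/2}$ are trivial. For every $k$ there is a metric that carries $k$ nondegenerate $\Z_2$-harmonic $1$-forms representing $h$, whose branching sets are disjoint parallel copies of $\Sigma$.
\end{enumerate}
\end{corollary}

We now compare these statements with earlier work.

\subsubsection*{Existence on closed manifolds}
He \cite{He22} produced nondegenerate forms using $\Z_3$ symmetry. Yan \cite{Yan} obtained them, for a suitable metric, on manifolds with $b^1>0$, by gluing small branching sets into the zeros of a harmonic $1$-form. Chen and He \cite{ChenHe} constructed them on every closed oriented $3$-manifold, which disproved the nonexistence conjecture for $S^3$ stated in \cite{HWZ}. Corollary \ref{S_1_Cor}(2) removes the restrictions on $b^1$ and on the dimension, and holds in every conformal class.

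\subsubsection*{Prescribed branching sets}
The cohomological obstruction is due to Haydys \cite{Haydys}, and a form of the condition on the normal bundle appears in \cite{HeSalm}. In the other direction, Salm \cite{Salm} used metrics with long necks to obtain $\Z_2$-harmonic $1$-forms on $3$-manifolds under a topological hypothesis. Chen, He and Salm \cite{CHS} realized every compact codimension-$2$ submanifold of $\R^n$ with trivial normal bundle, for a metric that is Euclidean near infinity. They also transplanted their models to closed manifolds with $b^1>0$. In $S^3$, Chen and He \cite{ChenHe} realized all split links with two components. Theorem \ref{S_1_Thm_existence} settles the question on closed manifolds, and it prescribes the cohomology class as well.

\subsubsection*{Calabi's method}
Calabi \cite{Calabi} makes a closed $1$-form harmonic by finding a divergence-free vector field that pairs positively with it. A version for $\Z_2$-harmonic forms was developed by Chen, He and Yan \cite{CHY}. The method needs a local model at every zero, which is hard to arrange in families. We instead ask only that the form and the field be nearly parallel in an $L^1$ sense. By the hypercircle inequality of Prager and Synge \cite{PS}, the form is then nearly harmonic for a conformal metric, whatever its zeros are.

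\medskip
The proof is easiest to describe by viewing the metric as an electrical conductivity. We cut off the harmonic representative near $\Sigma$ and insert a local solution with the desired leading term. This creates a source term in a thin shell. We cancel the source by currents along finitely many thin wires, which tap the potential of the original form farther from $\Sigma$. When $n\geq3$, the form can be aligned with the wires at an arbitrarily small $L^1$ cost. The remaining error is absorbed into the metric by integrating along meridians. That thin conducting fibers produce nonlocal effects in dimension three is well known in homogenization theory; see Camar-Eddine and Seppecher \cite{CS}. Theorems \ref{S_1_Thm_existence} and \ref{S_1_Thm_h} use only linear elliptic theory. Donaldson's deformation theorem enters in Theorem \ref{S_1_Thm_conformal} and Corollary \ref{S_1_Cor}(3).

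\subsection*{Notation}
From now on $n\geq3$, and $h\neq0$ is fixed. Functions, forms, vector fields and measures with values in $L$ are called \textbf{twisted}. A twisted function is the same as an odd function on the double cover of $M\setminus\Sigma$ defined by $L$. Parameter spaces $P$ are compact and metrizable, and families of smooth objects are continuous in the $C^\infty$ topology.

\section{Preliminaries}\label{S_2}

\subsection{Conductivities and harmonic representatives}
Identify a closed tubular neighborhood $T$ of $\Sigma$ with $\{|\zeta|\leq r_0\}\subset N$. Write $r=|\zeta|$ and $T_a=\{r\leq a\}$, and let $\p_\theta$ generate the rotation of the fibers. Fix a volume form $\mu$ on $M$ that is rotation invariant on $T$. Integrals and divergences are taken with respect to $\mu$.

The \textbf{conductivity} of a metric $g$ is the tensor $\sigma=(\mathrm{vol}_g/\mu)\,g^{-1}$, which we also view as a map $T^*M\to TM$. Since $n\geq3$, this is a bijection from metrics to positive definite symmetric tensors. Under it, $\rho\sigma$ corresponds to $\rho^{2/(n-2)}g$. A closed form $\omega$ is harmonic if and only if $\dv(\sigma\omega)=0$. For a $1$-form $\omega$ and a vector field $V$ we put
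\[
|\omega|^2=\sigma(\omega,\omega),\qquad |V|^2=\sigma^{-1}(V,V).
\]

Rotation by $2\pi$ acts on $L$ by $-1$. Hence $\p_\theta$ is invertible on twisted functions on each meridian, with
\[
(\p_\theta^{-1}e)(\theta)=-\frac12\int_0^{2\pi}e(\theta+t)\,\ud t .
\]
This has three consequences. First, by Cartan's formula, a closed twisted $1$-form $\omega$ on $T_a\setminus\Sigma$ has a unique twisted primitive, namely $\p_\theta^{-1}(\omega(\p_\theta))$. Second, twisted functions satisfy the Hardy inequality
\begin{equation}\label{S_2_Eqn_Hardy}
\|\phi/r\|_{L^2(T_a)}\leq C\|\ud\phi\|_{L^2(T_a)} .
\end{equation}
Third, the twisted vector field
\begin{equation}\label{S_2_Eqn_Theta}
\Theta e=(\p_\theta^{-1}e)\,\p_\theta
\end{equation}
satisfies $\dv\Theta e=e$, and it vanishes on every meridian on which $e$ vanishes.

Let $H$ be the Hilbert space of twisted functions $\phi$ on $M\setminus\Sigma$ with $\ud\phi\in L^2$. By \eqref{S_2_Eqn_Hardy}, compactly supported smooth functions are dense in $H$. The class $h$ has a smooth representative $\omega_0$ that vanishes near $\Sigma$, and its $L^2$ representatives form the affine space $\omega_0+\ud H$. By the Lax--Milgram theorem exactly one of them is harmonic for $\sigma$. We call it $\alpha_\sigma$, and we write $u_\sigma$ for its primitive on $T\setminus\Sigma$.

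Let $\omega$ be an $L^2$ representative of $h$, and let $V$ be a twisted $L^2$ field that is divergence free on $M\setminus\Sigma$. Then $V-\sigma\alpha_\sigma$ annihilates $\ud H$, so it is orthogonal to $\sigma(\alpha_\sigma-\omega)$. This gives the hypercircle inequality
\begin{equation}\label{S_2_Eqn_PS}
\int|\alpha_\sigma-\omega|^2\leq\int|V-\sigma\omega|^2 .
\end{equation}

\subsection{Analysis near the branching set}
The facts in this subsection are standard; see \cite{Donaldson,Mazzeo}. We include short proofs, since we need continuity in the metric.

Let $\cA^\gamma$ be the Fr\'echet space of smooth twisted functions $u$ on $T\setminus\Sigma$ such that $r^{-\gamma}X_1\cdots X_ku$ is bounded for all $k\geq0$ and all smooth vector fields $X_i$ tangent to $\Sigma$. If $y$ denotes coordinates on $\Sigma$, it is enough to test with $r\p_r,\p_\theta,\p_y$.

We call a metric \textbf{normalized} if it induces the fixed Euclidean structure on $N$. Any metric becomes normalized after pulling back by a diffeomorphism that is supported in $T$, fixes $\Sigma$ pointwise, and depends continuously on the metric. Indeed, the logarithm of the positive self-adjoint isometry from Section \ref{S_1} is a fiberwise linear vector field on $N$; we cut it off and take its time-one flow. For a normalized metric,
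\begin{equation}\label{S_2_Eqn_Lap}
r^2\Delta=\Lambda+rD,\qquad \Lambda=(r\p_r)^2+\p_\theta^2 .
\end{equation}
Here $D$ is a differential operator in $r\p_r,\p_\theta,\p_y$ whose coefficients are smooth in $(r,\theta,y)$ up to $r=0$. It preserves each $\cA^\gamma$.

\begin{lemma}\label{S_2_Lemma_model}
Let $k\geq0$ be an integer. Then $\Lambda:\cA^k\to\cA^k$ has a continuous linear right inverse $G_k$. Every element of its kernel is the sum of an element of $\cA^{k+1}$ and a term $\RRe(C\zeta^{k+1/2})$ with $C$ smooth, and this decomposition is continuous.
\end{lemma}
\begin{proof}
Put $t=\log(r_0/r)$, so that $\Lambda=\p_t^2+\p_\theta^2$. The Fourier modes are $e^{\pm i\nu\theta}$ with $\nu=\frac12,\frac32,\dots$. Define a fundamental solution $E$ on the whole cylinder as follows. On the modes with $\nu>k$ take $-e^{-\nu|t|}/2\nu$. On the modes with $\nu<k$ take $-\nu^{-1}\sinh(\nu t)$ for $t<0$ and $0$ for $t\geq0$. Then $e^{kt}E$ is integrable.

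Let $G_k$ be a Seeley extension to functions supported in $t\geq-1$, followed by convolution with $E$. Convolution commutes with $\p_t,\p_\theta,\p_y$, so $G_k$ is continuous on $\cA^k$. The last assertion follows from the Fourier expansion $\sum_{\nu>k}\RRe(C_\nu\zeta^\nu)$ of an element of the kernel.
\end{proof}

\begin{lemma}\label{S_2_Lemma_reg}
The map $\sigma\mapsto u_\sigma$ is continuous into $\cA^{1/2}$. For normalized $\sigma$, the form $\alpha_\sigma$ is $\Z_2$-harmonic if and only if
\[
u_\sigma=\RRe(B\zeta^{3/2})+w,\qquad B\in\Gamma(\Sigma,N^{-3/2}),\quad w\in\cA^2 .
\]
On the set of such $\sigma$, both $B$ and $w$ are continuous. The form is nondegenerate if and only if $B$ has no zero.
\end{lemma}
\begin{proof}
We may assume that $\sigma$ is normalized. Write $\alpha_\sigma=\omega_0+\ud\phi$. The flow of a vector field tangent to $\Sigma$ preserves $H$. Taking difference quotients in the weak equation, we find inductively that each $X_1\cdots X_k\phi$ lies in $H$ and depends continuously on $\sigma$. By \eqref{S_2_Eqn_Hardy}, all $(t,\theta,y)$-derivatives of $u_\sigma$ lie in $L^2(\ud t\,\ud\theta\,\ud y)$. Sobolev embedding gives $u_\sigma\in\cA^0$.

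Now $\Lambda u_\sigma=-rDu_\sigma\in\cA^1$. Applying Lemma \ref{S_2_Lemma_model} to $u_\sigma-G_1\Lambda u_\sigma$ gives $u_\sigma\in\RRe(A\zeta^{1/2})+\cA^1$. The condition $|\nabla\alpha_\sigma|\in L^2$ forces $A\equiv0$. Then $\Lambda u_\sigma\in\cA^2$, and a second application gives the stated expansion. Conversely, this expansion implies $|\nabla\alpha_\sigma|=O(r^{-1/2})$ and $|\alpha_\sigma|_g=\frac32|B|r^{1/2}+O(r)$.
\end{proof}

\subsection{Absorbing an error into the metric}
Let $v$ be a twisted function without critical points on a rotation invariant open subset of $T\setminus\Sigma$. Put
\begin{equation}\label{S_2_Eqn_S}
\begin{gathered}
X=\frac{\sigma\,\ud v}{|\ud v|^2},\qquad Y=-\Theta\dv(\sigma\,\ud v),\\
S(\sigma,v)=X\otimes Y+Y\otimes X-\IP{\ud v}{Y}\,X\otimes X .
\end{gathered}
\end{equation}
This is an untwisted symmetric tensor with $S(\sigma,v)\,\ud v=Y$. Therefore
\begin{equation}\label{S_2_Eqn_absorb}
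\dv\big((\sigma+S(\sigma,v))\,\ud v\big)=0 .
\end{equation}
Moreover, $S(\sigma,v)$ vanishes on every meridian on which $\dv(\sigma\,\ud v)$ vanishes.

\section{Ansatz for the gluing}\label{S_3}

In this section we construct exact solutions near $\Sigma$ with a prescribed leading term. We then splice them into the harmonic representative and study the resulting source term.

\subsection{Local solutions}

\begin{prop}\label{S_3_Prop_local}
Let $\sigma_p$, $p\in P$, be a family of normalized conductivities, and let $B_p$ be a family in $\Gamma^\times(N^{-3/2})$. Let $P_0\subset P$ be closed. Suppose that for $p\in P_0$ the form $\alpha_{\sigma_p}$ is nondegenerate with leading coefficient $B_p$. Then there are families of conductivities $\sigma_p'$ and of functions $v_p\in\RRe(B_p\zeta^{3/2})+\cA^2$, and a radius $r_1>0$, such that:
\begin{enumerate}
\item $\sigma_p'-\sigma_p$ is supported in $T$ and vanishes to infinite order along $\Sigma$;
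\item $\dv(\sigma_p'\,\ud v_p)=0$ and $\ud v_p\neq0$ on $T_{r_1}\setminus\Sigma$;
\item $\sigma'_p=\sigma_p$ and $v_p=u_{\sigma_p}$ for $p\in P_0$.
\end{enumerate}
\end{prop}
\begin{proof}
For $p\in P_0$, Lemma \ref{S_2_Lemma_reg} provides the remainder $w_p\in\cA^2$. Extend it continuously to $P$ by Dugundji's theorem. Suppressing $p$, put $v^1=\RRe(B\zeta^{3/2})+w$. By \eqref{S_2_Eqn_Lap}, $r^2\Delta v^1\in\cA^2$. For $k\geq2$ define inductively
\[
z_k=-G_k(r^2\Delta v^{k-1})\in\cA^k,\qquad v^k=v^{k-1}+z_k ,
\]
so that $r^2\Delta v^k=rDz_k\in\cA^{k+1}$.

Let $\chi$ be a compactly supported cutoff function equal to $1$ near $0$. As $a\to0$, the function $\chi(r/a)z_k$ tends to $0$ in $\cA^{k-1}$, uniformly in $p$. Hence, if $a_k\to0$ fast enough, the sum
\[
v=v^1+\sum_{k\geq2}\chi(r/a_k)z_k
\]
satisfies $v-v^k\in\cA^{k+1}$ for every $k$, continuously in $p$. It follows that $\Delta v$ and all its derivatives vanish to infinite order along $\Sigma$.

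Near $\Sigma$ we have $|\ud v|\geq cr^{1/2}$, uniformly in $p$. So the derivatives of the field $X$ in \eqref{S_2_Eqn_S} grow at most like powers of $1/r$. Thus $S(\sigma,v)$ extends smoothly across $\Sigma$ and vanishes there to infinite order. Put $\sigma'=\sigma+\chi(r/a)S(\sigma,v)$, with $a$ so small that this is defined and positive definite for all $p$. Then (1) holds, and (2) follows from \eqref{S_2_Eqn_absorb}. For $p\in P_0$ the function $v^1=u_\sigma$ is harmonic, so all the corrections vanish.
\end{proof}

\subsection{The approximate solution and its source}\label{S_3_2}
Let $\cD$ be the space of pairs $(\sigma,v)$, where $\sigma$ is a conductivity on $M$ and $v\in\cA^{1/2}$ satisfies $\dv(\sigma\,\ud v)=0$ on $T\setminus\Sigma$. For $0<\delta<r_0/5$, let $\chi_\delta$ be a fixed cutoff function of $r/\delta$ that equals $1$ for $r\leq4\delta$ and $0$ for $r\geq5\delta$. Given $(\sigma,v)\in\cD$, define
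\begin{equation}\label{S_3_Eqn_ansatz}
\omega=\alpha_\sigma+\ud\big(\chi_\delta(v-u_\sigma)\big),\qquad u=u_\sigma+\chi_\delta(v-u_\sigma).
\end{equation}
The form $\omega$ represents $h$, equals $\ud u$ on $T\setminus\Sigma$, and equals $\ud v$ on $T_{4\delta}\setminus\Sigma$. Its source $e=\dv(\sigma\omega)$ is supported in $\{4\delta\leq r\leq5\delta\}$ and is $O(\delta^{-3/2})$. Hence, locally uniformly on $\cD$,
\begin{equation}\label{S_3_Eqn_small}
\|e\|_{L^1}\leq C\delta^{1/2},\qquad |u|\leq C\delta^{1/2}\ \text{ on }\operatorname{supp}e .
\end{equation}

Put $\Omega=\{3\delta<r<r_0\}$, and let $\widetilde\Omega$ be its double cover. This cover is connected over each component of $\Omega$. A pair $(x,y)$ of points of $\widetilde\Omega$ is \textbf{uphill} if they lie in the same component and $u(y)>u(x)$.

\begin{definition}\label{S_3_Defn_adm}
The number $\delta$ is \textbf{admissible} for $(\sigma,v)$ if there are a smooth function $w\geq0$ on $M$, equal to $1$ outside a compact subset of $\Omega$, and a compactly supported finite positive measure $\pi$ on the set of uphill pairs, such that for every continuous twisted function $\phi$
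\begin{equation}\label{S_3_Eqn_plan}
\int\phi\,\dv(w\sigma\omega)=\int\big(\phi(y)-\phi(x)\big)\,\ud\pi(x,y).
\end{equation}
\end{definition}

In words, after a scalar change of conductivity the source can be cancelled by currents that run uphill. The next lemma is the only place where we use $h\neq0$.

\begin{lemma}\label{S_3_Lemma_adm}
Every point of $\cD$ has a neighborhood $\mathcal V$ and a number $\delta_0>0$ such that each $\delta\leq\delta_0$ is admissible for all pairs in $\mathcal V$.
\end{lemma}
\begin{proof}
We work on one component of $T$ at a time. Since $h\neq0$ and $M\setminus\Sigma$ is connected, unique continuation shows that $u_\sigma$ is not identically zero on this component. It is odd on a connected double cover, so it changes sign. Hopf's lemma, applied to a small ball in $\{u_\sigma>0\}$ that touches the zero set, gives a point with $0<r<r_0$ at which $u_\sigma=0$ and $\ud u_\sigma\neq0$.

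Around this point choose a flow box for the field $\sigma\,\ud u_\sigma$. For small $\delta$ it lies in $\{r>5\delta\}$, where $u=u_\sigma$. It has coordinates $(u,z)$, with $|u|<3c$ and with $z$ constant along flow lines. The field is divergence free, so
\[
\sigma(\ud u,\ud\phi)\,\mu=\p_u\phi\;a(z)\,\ud u\,\ud z
\]
for a positive function $a$. Let $\kappa(u)$ be even, equal to $1$ for $|u|\leq c$, zero for $|u|\geq2c$, and monotone in between. Let $0\leq b(z)\leq1$ be a nonzero bump function, and put $s=\kappa(u)b(z)$. Then
\[
-\int\phi\,\dv(s\sigma\omega)=\iint\kappa\,\p_u\phi\;ab\,\ud u\,\ud z=-\iint\kappa'\phi\;ab\,\ud u\,\ud z=\int\phi\,\ud\lambda .
\]
Here $\lambda$ is a positive measure on $\{u\geq c\}\subset\widetilde\Omega$, of mass $\|\lambda\|=2\int ab\,\ud z$. We obtain it by moving the part in $\{u\leq-c\}$ to the other sheet, using that $\phi$ is odd.

In the same way, choose at each point the sheet on which $e\leq0$. This gives $\int\phi\,e=-\int\phi\,\ud\nu$, where $\nu$ is a positive measure of mass $\|e\|_{L^1}$ lying over $\operatorname{supp}e$. By \eqref{S_3_Eqn_small}, for small $\delta$ we have $\|\nu\|\leq\|\lambda\|$, and $|u|\leq c/2$ on $\operatorname{supp}\nu$. Then
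\[
w=1-\frac{\|\nu\|}{\|\lambda\|}\,s,\qquad \pi=\frac{\nu\otimes\lambda}{\|\lambda\|}
\]
satisfy Definition \ref{S_3_Defn_adm}.

For nearby $\sigma$, the flow box can be chosen at a fixed positive distance from $\Sigma$, with the same $c$ and with $\|\lambda\|$ bounded below. So $\delta_0$ is locally uniform.
\end{proof}

\section{Wires and gluing}\label{S_4}

We now cancel the source approximately by a conformal change of the metric, and then remove the remaining error.

\subsection{A relaxed form of Calabi's method}
For a twisted $1$-form $\omega$ and a twisted vector field $V$, define the \textbf{cost}
\[
\cC(\omega,V)=\int\big(|\omega||V|-\IP{\omega}{V}\big)\geq0 .
\]
If $\omega$ is continuous, the cost also makes sense when $V$ is a vector-valued measure. For example, a path $\gamma$ in $\widetilde\Omega$ defines the measure $[\gamma]:\omega\mapsto\int_\gamma\omega$, and
\[
\cC(\omega,[\gamma])=\int\big(|\omega||\dot\gamma|-\omega(\dot\gamma)\big)\ud t .
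\]
The cost is subadditive and positively homogeneous in each argument. It is at most $2\int|\omega||V|$, and it vanishes if $V=w\sigma\omega$ with $w\geq0$.

\begin{lemma}\label{S_4_Lemma_Calabi}
Let $\omega$ be a smooth $L^2$ representative of $h$. Let $V$ be a smooth divergence-free twisted field that equals $\sigma\omega$ outside a compact set $Q\subset M\setminus\Sigma$. For $\eta>0$ put
\[
\rho=\Big(\frac{|V|^2+\eta}{|\omega|^2+\eta}\Big)^{1/2}.
\]
Then $\rho$ is smooth and positive, it equals $1$ wherever $V=\sigma\omega$, and
\[
\int\rho\,|\alpha_{\rho\sigma}-\omega|^2\leq2\,\cC(\omega,V)+o(1)\qquad\text{as }\eta\to0 .
\]
The error term is uniform in compact families with $Q$ fixed.
\end{lemma}
\begin{proof}
Apply \eqref{S_2_Eqn_PS} to the conductivity $\rho\sigma$. The left side above is then at most the integral of
\[
\rho|\omega|^2+\rho^{-1}|V|^2-2\IP{\omega}{V}.
\]
This function vanishes outside $Q$. On $Q$ it is at most $2(|\omega|^2+\eta)^{1/2}(|V|^2+\eta)^{1/2}-2\IP{\omega}{V}$.
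\end{proof}

We also need a right inverse of the divergence on $\Omega$.

\begin{lemma}\label{S_4_Lemma_R}
There is a linear operator $R$, from compactly supported twisted measures on $\Omega$ to twisted $L^1$ vector fields, with $\dv R\nu=\nu$. For measures supported in a fixed compact set, it has the following properties.
\begin{enumerate}
\item The fields $R\nu$ are supported in a fixed compact subset of $\Omega$.
\item If $\nu_j\to\nu$ weakly with bounded mass, then $R\nu_j\to R\nu$ in $L^1$.
\item $R\nu$ is smooth wherever $\nu$ is, and $R$ is continuous on smooth data.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a conductivity $\sigma_0$. Let $K$ be a properly supported parametrix on $\Omega$ for $\dv\circ\,\sigma_0\ud$, acting on twisted functions. Then $F=1-\dv\circ\,\sigma_0\ud K$ is a properly supported smoothing operator. Put $R=\sigma_0\ud K+\Theta F$, with $\Theta$ as in \eqref{S_2_Eqn_Theta}.

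Since $\Omega$ is rotation invariant, (1) holds. The operator $R$ is the sum of a pseudodifferential operator of order $-1$ and a smoothing operator, which gives (3). Its kernel is smooth off the diagonal and is $O(\mathrm{dist}^{1-n})$. Hence $x\mapsto R\delta_x$ is continuous into $L^1$, which gives (2).
\end{proof}

\subsection{Wires}
The following proposition is the core of the argument.

\begin{prop}\label{S_4_Prop_wires}
Let $(\sigma_p,v_p)$, $p\in P$, be a family in $\cD$, and let $\delta$ be admissible for each of its members. For every $\epsilon>0$ there is a family of smooth positive functions $\rho_p$, equal to $1$ outside $\Omega$, such that
\[
\|\alpha_{\rho_p\sigma_p}-\ud v_p\|_{L^2(T_{3\delta})}\leq\epsilon .
\]
Moreover, $\rho_p\equiv1$ for all $p$ in the set $P_0=\{p:v_p=u_{\sigma_p}\}$.
\end{prop}
\begin{proof}
Let $\omega_p$ be the forms \eqref{S_3_Eqn_ansatz}, and put $\epsilon_1=\epsilon^2/10$. We shall construct families of smooth twisted functions $\psi_p$ and smooth divergence-free twisted fields $V_p$ such that
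\begin{equation}\label{S_4_Eqn_goal}
\cC(\omega_p+\ud\psi_p,V_p)<4\epsilon_1 .
\end{equation}
Both $\psi_p$ and $V_p-\sigma_p\omega_p$ will be supported in a fixed compact subset of $\Omega$, and both will vanish for $p\in P_0$. The proposition then follows from Lemma \ref{S_4_Lemma_Calabi}, because on $T_{3\delta}$ we have $\rho_p=1$ and $\omega_p+\ud\psi_p=\ud v_p$.

\smallskip\noindent\emph{Step 1: wires for one parameter.}
Fix $q\in P\setminus P_0$, and take $w$ and $\pi$ from Definition \ref{S_3_Defn_adm}. Approximate $\pi$ weakly by a finite sum $\sum t_j\delta_{(x_j,y_j)}$ of the same mass, with $t_j>0$ and each $(x_j,y_j)$ uphill. Join $x_j$ to $y_j$ by a smooth path $\gamma_j$ in $\widetilde\Omega$. Since $n\geq3$, after a small perturbation these paths project to disjoint embedded arcs in $\Omega$. Put
\begin{equation}\label{S_4_Eqn_local}
J=\sum_jt_j[\gamma_j],\qquad Y_p=-R\dv(w\sigma_p\omega_p+J).
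\end{equation}
Then $w\sigma_p\omega_p+Y_p+J$ is divergence free for every $p$.

The measure $\dv J$ sends $\phi$ to $-\sum t_j(\phi(y_j)-\phi(x_j))$. By \eqref{S_3_Eqn_plan}, the measure $\dv(w\sigma_q\omega_q+J)$ tends weakly to zero as the approximation improves. Its mass stays bounded and its support stays in a fixed compact set. By Lemma \ref{S_4_Lemma_R}(2) we may therefore assume that, at $p=q$,
\begin{equation}\label{S_4_Eqn_Y}
\int|\omega_p||Y_p|<\epsilon_1 .
\end{equation}

Next we align the form with the wires. Since $\int_{\gamma_j}\omega_q>0$, there is a constant $c_j>0$ such that the covector $c_j\sigma_q^{-1}\dot\gamma_j$ has the same integral over $\gamma_j$ as $\omega_q$. The bundle $L$ is trivial near the arc. By prescribing a $1$-jet along the arc, we find a twisted function $\psi_j\in C_c^\infty(\Omega)$ that is zero at both endpoints and satisfies
\[
\omega_q+\ud\psi_j=c_j\sigma_q^{-1}\dot\gamma_j\quad\text{at each point of }\gamma_j .
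\]
Now cut off $\psi_j$ in small balls about the two endpoints, so that it vanishes near them. Because $\psi_j$ is zero at the endpoints, its differential stays bounded as the balls shrink. So we may assume that, at $p=q$,
\begin{equation}\label{S_4_Eqn_align}
\sum_jt_j\,\cC(\omega_p+\ud\psi_j,[\gamma_j])<\epsilon_1 .
\end{equation}
With $w,t_j,\gamma_j,\psi_j$ fixed, \eqref{S_4_Eqn_Y} and \eqref{S_4_Eqn_align} hold for all $p$ in a neighborhood of $q$ in $P\setminus P_0$.

For $p\in P_0$ we have $\dv(\sigma_p\omega_p)=0$. So on a neighborhood $W_0$ of $P_0$ both inequalities hold with $w=1$ and no wires.

\smallskip\noindent\emph{Step 2: patching.}
Cover $P$ by $W_0$ and finitely many of the other neighborhoods $W_1,\dots,W_m$. Let $\theta_0,\dots,\theta_m$ be a subordinate partition of unity. The two inequalities are strict on the compact sets $\operatorname{supp}\theta_i$, so they survive $C^1$-small perturbations of the paths. We may therefore assume that all the arcs, for all the $W_i$ together, are disjoint.

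Sum the divergence-free fields of Step 1 with the weights $\theta_i(p)$. The result is a divergence-free measure
\[
V_p=V_p^0+\sum_jt_j(p)[\gamma_j],
\]
where $j$ now runs over all the arcs. The field $V_p^0$ is a convex combination of the fields $w\sigma_p\omega_p+Y_p$. By \eqref{S_4_Eqn_Y},
\[
\cC(\omega_p,V_p^0)\leq2\epsilon_1 .
\]
By Lemma \ref{S_4_Lemma_R}(3), $V_p^0$ is bounded on $\Omega$, uniformly in $p$, outside any neighborhood of the finitely many endpoints.

Let $\vartheta:P\to[0,1]$ be continuous, zero on $P_0$, and equal to $1$ on $\operatorname{supp}\theta_i$ for all $i\geq1$. Let $\chi_{j,\tau}$ be a cutoff function that equals $1$ near the $j$-th arc, is supported within distance $\tau$ of it, and has $|\ud\chi_{j,\tau}|\leq C/\tau$. Put
\[
\psi_p=\vartheta(p)\sum_j\chi_{j,\tau}\psi_j .
\]
For small $\tau$ the summands have disjoint supports. These supports stay a fixed distance from all the endpoints and have volume $O(\tau^{n-1})$. Hence
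\begin{equation}\label{S_4_Eqn_dim}
\cC(\ud\psi_p,V_p^0)\leq2\int|\ud\psi_p||V_p^0|\leq C\tau^{n-2}.
\end{equation}
Whenever $t_j(p)>0$, we have $\psi_p=\psi_j$ near $\gamma_j$. So \eqref{S_4_Eqn_align} and subadditivity give
\[
\cC(\omega_p+\ud\psi_p,V_p)\leq3\epsilon_1+C\tau^{n-2}.
\]
Since $n\geq3$, we can fix $\tau$ so that the right side is less than $4\epsilon_1$.

\smallskip\noindent\emph{Step 3: smoothing.}
Each arc lies in a coordinate chart. Mollify $[\gamma_j]$ in this chart to get a smooth field $J_j$. This field is an average of small translates of $[\gamma_j]$, and the cost is convex in its second argument. Hence, as the mollification radius tends to zero,
\[
\cC(\omega_p+\ud\psi_p,J_j)\leq\cC(\omega_p+\ud\psi_p,[\gamma_j])+o(1)
\]
uniformly in $p$. Also $\dv J_j\to\dv[\gamma_j]$ weakly with bounded mass.

Replace $[\gamma_j]$ by $J_j$ in \eqref{S_4_Eqn_local} and form $V_p$ as before. It is now a family of smooth divergence-free fields. By Lemma \ref{S_4_Lemma_R}(2), $V_p^0$ changes by $o(1)$ in $L^1$, while the forms $\omega_p+\ud\psi_p$ are fixed and uniformly bounded on $\Omega$. So \eqref{S_4_Eqn_goal} holds for a small radius. Finally, on $P_0$ we have $\theta_0=1$ and $\vartheta=0$, so $V_p=\sigma_p\omega_p$ and $\psi_p=0$ there.
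\end{proof}

\subsection{Gluing}
We can now prove a parametric and relative existence theorem. From here on, $\mathcal S=\{\delta\leq r\leq2\delta\}$, and $\chi$ is a cutoff function of $r$ that equals $1$ near $T_\delta$ and is supported in the interior of $T_{2\delta}$.

\begin{theorem}\label{S_4_Thm_family}
Let $g_p$, $p\in P$, be a family of metrics, let $B_p$ be a family in $\Gamma^\times(N^{-3/2})$, and let $U$ be a neighborhood of $\Sigma$. Suppose that $g_p\in\cN_h$ and $B(g_p)=B_p$ for all $p$ in a closed set $P_0\subset P$. Then there is a family $g_p'\in\cN_h$ such that:
\begin{enumerate}
\item $B(g_p')=B_p$ for all $p$;
\item $g'_p-g_p$ is supported in $U$ and vanishes to infinite order along $\Sigma$;
\item $g_p'=g_p$ for $p\in P_0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $T\subset U$. We may assume that the metrics are normalized. Apply Proposition \ref{S_3_Prop_local}, rename $\sigma_p'$ as $\sigma_p$, and shrink $T$ to $T_{r_1}$. Then $(\sigma_p,v_p)$ is a family in $\cD$, and $\ud v_p\neq0$ on $T\setminus\Sigma$. By Lemma \ref{S_3_Lemma_adm} and compactness, some $\delta$ is admissible for all $p$. Fix it, and let $\rho_p$ be given by Proposition \ref{S_4_Prop_wires} for a small $\epsilon$.

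On $T_{3\delta}\setminus\Sigma$ write $\alpha_{\rho_p\sigma_p}=\ud(v_p+\phi_p)$. The function $\phi_p$ is $\sigma_p$-harmonic and $\|\ud\phi_p\|_{L^2}\leq\epsilon$. By \eqref{S_2_Eqn_Hardy} and interior estimates,
\[
\|\phi_p\|_{C^k(\mathcal S)}\leq C_k\epsilon ,
\]
with $C_k$ independent of $p$ and $\epsilon$. Consider the $L^2$ representative
\[
\beta_p=\alpha_{\rho_p\sigma_p}-\ud(\chi\phi_p)
\]
of $h$. It equals $\ud v_p$ on $T_\delta\setminus\Sigma$, and it is $\rho_p\sigma_p$-harmonic outside $\operatorname{supp}\ud\chi$. On $\mathcal S$ its primitive is $v_p'=v_p+(1-\chi)\phi_p$.

For small $\epsilon$, the function $v_p'$ has no critical point on $\mathcal S$. The tensor $S_p=S(\sigma_p,v_p')$ is then supported in the interior of $\mathcal S$ and is $O(\epsilon)$. Since $\rho_p=1$ on $\mathcal S$, the tensor $\rho_p\sigma_p+S_p$ is positive definite. Let $g_p'$ be the corresponding metric.

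By \eqref{S_2_Eqn_absorb}, $\beta_p$ is the harmonic representative of $h$ for $g_p'$. By Lemma \ref{S_2_Lemma_reg}, it is nondegenerate with leading coefficient $B_p$. This proves (1), and (2) holds by construction. For $p\in P_0$ we have $\rho_p\equiv1$, $\phi_p=0$ and $S_p=0$, which gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{S_1_Thm_existence}]
The harmonic representative of the zero class is zero, and the leading coefficient of a nondegenerate form trivializes $N^{-3/2}$. So both conditions are necessary. The rest is Theorem \ref{S_4_Thm_family} with $P$ a point and $P_0$ empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{S_1_Thm_h}]
The map $B$ is continuous by Lemma \ref{S_2_Lemma_reg}. Suppose we are given a family $g_p\in\cN_h$ for $p\in\p D^k$, together with an extension of $B(g_p)$ to a map $D^k\to\Gamma^\times(N^{-3/2})$. The space of all metrics is convex, so $g_p$ extends to a family of metrics over $D^k$. Theorem \ref{S_4_Thm_family} turns this into a lift to $\cN_h$ that is unchanged on $\p D^k$. Thus $B$ has the right lifting property for $\p D^k\subset D^k$, for all $k\geq0$. Such a map is a surjective Serre fibration and a weak homotopy equivalence.

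If $N^{-3/2}$ is trivial, then $\Gamma^\times(N^{-3/2})\cong C^\infty(\Sigma,\CC^\times)$. The components of this space are indexed by $H^1(\Sigma;\Z)$, and each is homotopy equivalent to $(S^1)^{b_0(\Sigma)}$.
\end{proof}

\section{Applications and discussion}\label{S_5}

\subsection{Fixing the conformal class}
The wires change the metric conformally, but the tensors \eqref{S_2_Eqn_S} do not. We now dispense with these tensors by moving the branching set. For $\Sigma'$ close to $\Sigma$, let $\alpha_{\sigma,\Sigma'}$ be the harmonic representative of $h$ with branching set $\Sigma'$. Pulling back by diffeomorphisms shows that it depends continuously on $(\sigma,\Sigma')$.

We use Donaldson's deformation theorem in the following form. The smoothness of the solution map is part of the Nash--Moser--Hamilton implicit function theorem \cite{Hamilton} by which it is proved.

\begin{theorem}[Donaldson \cite{Donaldson}]\label{S_5_Thm_Don}
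Suppose that $\alpha_{\sigma_*,\Sigma}$ is nondegenerate. Then there is a smooth tame map $\sigma\mapsto\Sigma(\sigma)$, from a $C^\infty$-neighborhood of $\sigma_*$ to normal graphs over $\Sigma$, such that $\Sigma(\sigma_*)=\Sigma$ and each $\alpha_{\sigma,\Sigma(\sigma)}$ is nondegenerate.
\end{theorem}

In particular, for $\sigma$ near $\sigma_*$ and some $k$, the graph $\Sigma(\sigma)$ lies within distance $C\|\sigma-\sigma_*\|_{C^k}$ of $\Sigma$. The next lemma extends Theorem \ref{S_5_Thm_Don} to changes of the metric that may be very large, provided their effect near $\Sigma$ is small.

\begin{lemma}\label{S_5_Lemma_stab}
Suppose that $\alpha_{\sigma_*,\Sigma}$ is nondegenerate and has no zero on $T_{3\delta}\setminus\Sigma$. Let $\cW$ be a $C^\infty$-neighborhood of $\Sigma$. Then there are $\epsilon>0$ and a family $\Sigma_S\in\cW$, indexed by a compact metrizable space $\cK$, with the following property. Let $\sigma_S$, $S\in\cK$, be any family of conductivities that equal $\sigma_*$ on $T_{3\delta}$ and satisfy
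\begin{equation}\label{S_5_Eqn_close}
\|\alpha_{\sigma_S,\Sigma_S}-\alpha_{\sigma_*,\Sigma_S}\|_{L^2(T_{3\delta})}\leq\epsilon .
\end{equation}
Then $\alpha_{\sigma_S,\Sigma_S}$ is nondegenerate for some $S\in\cK$.
\end{lemma}
\begin{proof}
Shrink $\cW$ so that its members $\Sigma'$ lie in $T_{\delta/2}$, and so that the forms $\alpha_{\sigma_*,\Sigma'}$ are uniformly bounded in $L^2$ and uniformly bounded away from zero on $\mathcal S$. Let $\phi$ be a twisted $\sigma_*$-harmonic function on $T_{3\delta}\setminus\Sigma'$ with $\|\ud\phi\|_{L^2}\leq\epsilon$. For small $\epsilon$, interior estimates and \eqref{S_2_Eqn_absorb} show that
\begin{equation}\label{S_5_Eqn_beta}
\beta=\alpha_{\sigma_*,\Sigma'}+\ud(\chi\phi)
\end{equation}
is harmonic for $\sigma_*+S'$, where $S'$ is given by \eqref{S_2_Eqn_S} and is supported in $\mathcal S$. Moreover $\|S'\|_{C^k}\leq C_k\epsilon$, with $C_k$ independent of $\Sigma'$, $\phi$ and $\epsilon$.

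Let $\cK$ be the set of symmetric tensors $S$ supported in $\mathcal S$ with $\|S\|_{C^k}\leq C_k\epsilon$ for all $k$. It is convex and compact in the $C^\infty$ topology. For small $\epsilon$, Theorem \ref{S_5_Thm_Don} defines $\Sigma_S=\Sigma(\sigma_*+S)\in\cW$ for all $S\in\cK$.

Given the family $\sigma_S$, write $\alpha_{\sigma_S,\Sigma_S}-\alpha_{\sigma_*,\Sigma_S}=\ud\phi_S$ on $T_{3\delta}\setminus\Sigma_S$. The construction above, applied to $(\Sigma_S,\phi_S)$, defines a continuous map $S\mapsto S'$ from $\cK$ to itself. By the Schauder--Tychonoff theorem it has a fixed point $S$.

At the fixed point, \eqref{S_5_Eqn_beta} is an $L^2$ representative of $h$ that is branched along $\Sigma_S$ and harmonic for $\sigma_*+S$. By uniqueness it is $\alpha_{\sigma_*+S,\Sigma_S}$, which is nondegenerate. Near $\Sigma_S$ this form coincides with $\alpha_{\sigma_S,\Sigma_S}$, and the two metrics coincide there as well.
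\end{proof}

\begin{proof}[Proof of Theorem \ref{S_1_Thm_conformal}]
Let $\sigma$ be the conductivity of $g$. By Theorem \ref{S_4_Thm_family} there is a conductivity $\sigma_*$ such that $\alpha_{\sigma_*,\Sigma}$ is nondegenerate and $\sigma_*-\sigma$ vanishes to infinite order along $\Sigma$. We can make $\sigma_*$ equal to $\sigma$ on $T_a$ by a change that is $O(a^2)$ in every $C^k$ norm. By Theorem \ref{S_5_Thm_Don}, the branching set then moves by $O(a^2)$, so for small $a$ it stays in the interior of $T_a$. We replace $\Sigma$ by this new branching set and choose $T$ and $\mu$ afresh. Thus we may assume that $T\subset U$ and that $\sigma_*=\sigma$ on $T$.

Now $(\sigma,u_{\sigma_*})\in\cD$. Take $\mathcal V$ and $\delta_0$ from Lemma \ref{S_3_Lemma_adm}, and fix $\delta\leq\delta_0$ small enough for Lemma \ref{S_5_Lemma_stab}. For $\Sigma'$ near $\Sigma$, choose a diffeomorphism $\Phi$ supported in $T_\delta$ with $\Phi(\Sigma)=\Sigma'$. We take $\Phi$ to be continuous in $\Sigma'$ and equal to the identity when $\Sigma'=\Sigma$. Write $\Phi^*\sigma$ for the conductivity of the pulled-back metric. By Lemma \ref{S_2_Lemma_reg}, for all $\Sigma'$ in a small neighborhood $\cW$ of $\Sigma$,
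\[
(\Phi^*\sigma,\,u_{\Phi^*\sigma_*})\in\mathcal V .
\]

Let $\epsilon$ and $\Sigma_S$, $S\in\cK$, be given by Lemma \ref{S_5_Lemma_stab}. Apply Proposition \ref{S_4_Prop_wires} to the corresponding pairs, with $P=\cK$, and push forward by the diffeomorphisms. We obtain functions $\rho_S$, equal to $1$ outside $\Omega$, such that $\sigma_S=\rho_S\sigma$ satisfies \eqref{S_5_Eqn_close}. So $\alpha_{\rho_S\sigma,\Sigma_S}$ is nondegenerate for some $S$. We take $\Sigma'=\Sigma_S$ and $e^f=\rho_S^{2/(n-2)}$.
\end{proof}

\subsection{Proof of Corollary \ref{S_1_Cor}}
\subsubsection*{Proof of \textup{(1)}}
For a link $\Sigma\subset S^3$ the bundle $L$ is unique, and every complex line bundle over $\Sigma$ is trivial. Let $\widehat M$ be the double branched cover. The twisted cohomology of $T\setminus\Sigma$ vanishes, so $H^1(S^3\setminus\Sigma;L)$ is the anti-invariant part of $H^1(\widehat M;\R)$. The invariant part is $H^1(S^3;\R)=0$. Thus a nonzero class exists exactly when $H_1(\widehat M;\Z)$ is infinite, that is, when the determinant of $\Sigma$ is zero. Now apply Theorem \ref{S_1_Thm_existence}.

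\subsubsection*{Proof of \textup{(2)}}
Let $D_0,D_1$ be disjoint flat $(n-1)$-discs in a coordinate ball, and let $\Sigma=\p D_0\cup\p D_1$. Define $L$ by cutting the trivial bundle along the discs and regluing with the sign $-1$. The outward conormals of the discs trivialize $N$, and they lift to the double cover defined by $L$. So $N^{1/2}$ is trivial.

Let $\phi$ be a function on $M$ that equals $0$ near $D_0$ and $1$ near $D_1$. Then $\ud\phi$ defines a closed twisted form. A twisted primitive would equal $\phi$ plus a constant on the connected set $M\setminus(D_0\cup D_1)$. It would also be locally constant, and hence zero, near both components of $\Sigma$. This is impossible. So the class of $\ud\phi$ is nonzero, and Theorem \ref{S_1_Thm_conformal} applies.

\subsubsection*{Proof of \textup{(3)}}
Trivialize $N$ and fix $k$ distinct constant sections in the interior of $T$. Suppose inductively that $\sigma$ carries nondegenerate forms whose branching sets $\Sigma_1,\dots,\Sigma_j$ are graphs close to the first $j$ sections. Let $\Sigma'$ be the next section. Apply Lemma \ref{S_5_Lemma_stab} to each $\Sigma_i$, with $\sigma_*=\sigma$ and with tubes that avoid $\Sigma'$. This gives numbers $\epsilon_i$ and compact families $\Sigma_{i,S}$.

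Near $\Sigma'$, each form $\alpha=\alpha_{\sigma,\Sigma_{i,S}}$ has a twisted primitive, since $\Sigma'\subset T\setminus\Sigma_{i,S}$. So does the closed $(n-1)$-form $\iota_{\sigma\alpha}\mu$, since $\dim\Sigma'=n-2$. By compactness these primitives can be taken uniformly bounded. Cut them off with a logarithmic cutoff function around the codimension-$2$ set $\Sigma'$. We obtain a representative $\omega$ of $h$ and a divergence-free field $V$ that vanish on a neighborhood $U'$ of $\Sigma'$. They agree with $\alpha$ and $\sigma\alpha$ on the tubes, and $\|V-\sigma\omega\|_{L^2}\leq\min_i\epsilon_i$.

By \eqref{S_2_Eqn_PS}, every conductivity that equals $\sigma$ outside $U'$ satisfies \eqref{S_5_Eqn_close} for each $i$. It therefore carries nondegenerate forms branched near $\Sigma_1,\dots,\Sigma_j$. By Theorem \ref{S_1_Thm_existence}, some such conductivity also carries one branched along $\Sigma'$. This completes the induction. \qed

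\subsection{Discussion}
Part (3) shows that the local uniqueness in Donaldson's deformation theory has no global counterpart. The metric, the cohomology class and the isotopy class of the branching set do not determine a nondegenerate form.

Our results have two limitations. First, the forms we construct may have ordinary zeros away from $\Sigma$, and we do not control them. In dimension three, regular zeros can be traded for additional small branching circles by the gluing theorem of \cite{Yan}. Second, the change of metric has small support but is not small in $C^0$. So we do not decide existence for a completely prescribed metric, which is the setting of the $G_2$ applications in \cite{Yan} and of the results and conjecture in \cite{HWZ,Sun}.

\begin{thebibliography}{CHY26}

\bibitem[Cal69]{Calabi} E. Calabi, \emph{An intrinsic characterization of harmonic one-forms}, in: Global Analysis (Papers in Honor of K. Kodaira), Univ. Tokyo Press, 1969, 101--117.

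\bibitem[CS02]{CS} M. Camar-Eddine and P. Seppecher, \emph{Closure of the set of diffusion functionals with respect to the Mosco-convergence}, Math. Models Methods Appl. Sci. \textbf{12} (2002), 1153--1176.

\bibitem[CH26]{ChenHe} J. Chen and S. He, \emph{Examples of $\Z/2$-harmonic $1$-forms}, arXiv:2609.18915.

\bibitem[CHS26]{CHS} J. Chen, S. He and W. A. Salm, \emph{Prescribed singular sets for $\Z/2$-harmonic $1$-forms on $\R^n$}, arXiv:2609.13059.

\bibitem[CHY26]{CHY} J. Chen, S. He and D. Yan, \emph{Calabi surgery for $\Z/2$ harmonic $1$-forms}, arXiv:2607.24281.

\bibitem[Don21]{Donaldson} S. Donaldson, \emph{Deformations of multivalued harmonic functions}, Q. J. Math. \textbf{72} (2021), 199--235.

\bibitem[Ham82]{Hamilton} R. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. \textbf{7} (1982), 65--222.

\bibitem[Hay22]{Haydys} A. Haydys, \emph{Seiberg--Witten monopoles and flat $PSL(2,\R)$-connections}, Adv. Math. \textbf{409} (2022).

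\bibitem[He22]{He22} S. He, \emph{Existence of nondegenerate $\Z_2$ harmonic $1$-forms via $\Z_3$ symmetry}, arXiv:2202.12283.

\bibitem[He23]{He23} S. He, \emph{The branched deformations of the special Lagrangian submanifolds}, Geom. Funct. Anal. \textbf{33} (2023).

\bibitem[HS26]{HeSalm} S. He and W. A. Salm, \emph{Metric perturbations and deformations of $k$-nondegenerate $\Z/2$-harmonic $1$-forms}, arXiv:2603.14949.

\bibitem[HWZ24]{HWZ} S. He, R. Wentworth and B. Zhang, \emph{$\Z/2$ harmonic $1$-forms, $\R$-trees, and the Morgan--Shalen compactification}, arXiv:2409.04956.

\bibitem[Maz91]{Mazzeo} R. Mazzeo, \emph{Elliptic theory of differential edge operators I}, Comm. Partial Differential Equations \textbf{16} (1991), 1615--1664.

\bibitem[PS47]{PS} W. Prager and J. L. Synge, \emph{Approximations in elasticity based on the concept of function space}, Quart. Appl. Math. \textbf{5} (1947), 241--269.

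\bibitem[Sal24]{Salm} W. A. Salm, \emph{Construction of $\Z_2$-harmonic $1$-forms on closed $3$-manifolds with long cylindrical necks}, preprint, 2024.

\bibitem[Sun26]{Sun} W. Sun, \emph{A Seifert dichotomy for $\Z/2$-harmonic one-forms}, arXiv:2609.11429.

\bibitem[Tau13]{Taubes} C. H. Taubes, \emph{$PSL(2;\CC)$ connections on $3$-manifolds with $L^2$ bounds on curvature}, Camb. J. Math. \textbf{1} (2013), 239--397.

\bibitem[Yan25]{Yan} D. Yan, \emph{On nondegenerate $\Z_2$-harmonic $1$-forms with shrinking branching sets}, arXiv preprint, October 2025.

\end{thebibliography}
\end{document}
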